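\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the zero modes of Pauli operators\\ with random magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Pauli operator $\mathbb{P}_{tA}=\D_{tA}^2$ in three dimensions,
where $\vec A$ is a bounded random vector potential of alloy type, and obtain
two results: (i) on a torus of side $N$, the least coupling $t$ which produces
a zero mode is of exact order $(\log N)^{-1/3}$, with probability tending to
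one; (ii) in $\R^3$, for all small $t>0$, the density of states of $\D_{tA}$
near zero energy lies between $\exp(-Ct^{-3})$ and $\exp(-ct^{-3})$. The
integrated density of states of $\mathbb{P}_{tA}$ is of the free order
$\lambda^{3/2}$ down to exponentially small energies, but of order
$\lambda^{1/2}$ as $\lambda\to0$. The results also hold for random electric
potentials.
\end{abstract}

\section{Introduction}

Let $\bs=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices, and let $\vec A$
be a vector potential with magnetic field $\vec B=\mathrm{curl}\,\vec A$. The
Weyl--Dirac and Pauli operators act in $[L^2(\R^3)]^2$ as
\begin{equation}
\D_A=\bs\cdot\Bigl(\frac1i\nabla+\vec A\Bigr),\qquad \mathbb{P}_A=\D_A^2 .
\end{equation}
We write $\D$ for $\D_0$. A non-zero element of $\ker\D_A=\ker\mathbb{P}_A$ is
called a zero mode. Zero modes first drew attention because they cause an atom
of large nuclear charge to collapse in its own magnetic field \cite{FLL}.

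The basic example is due to Loss and Yau \cite{LY}. For a constant spinor
$\phi\neq0$, set
\begin{equation}\label{LY}
\psi=\frac{(1+i\bs\cdot x)\phi}{(1+|x|^2)^{3/2}},\qquad
\vec A=-\frac{3}{1+|x|^2}\,\frac{\psi^*\bs\psi}{|\psi|^2}.
\end{equation}
Then $\D\psi=3(1+|x|^2)^{-1}\psi=-\bs\cdot\vec A\,\psi$. Every dilate
$L^{-1}\vec A(x/L)$ has a z ero mode too. An arbitrarily weak field can
therefore have one, if it is suitably arranged over a large enough region.

Such arrangements are exceptional. Balinsky and Evans \cite{BE} showed that,
for $|\vec B|\in L^{3/2}(\R^3)$, the couplings $t$ at which $\mathbb{P}_{tA}$
has a zero mode form a discrete set, and that an open dense set of fields has
none. Elton \cite{El} proved that the potentials with exactly one zero mode
form a hypersurface. The least values of $\|\vec A\|_3$ and $\|\vec B\|_{3/2}$
which permit a zero mode were found by Frank and Loss \cite{FL} and by Wang and
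Zhang \cite{WZ}. These theorems concern a localized field, and they leave two
questions open. How strong must a \emph{typical} field filling a large region
be before it has a zero mode? And are zero modes so rare that they have no
effect on the spectrum in such a field? For a bounded potential in a cube of
side $N$, the norm criteria exclude only couplings $t\le c/N$.

The second question has been much debated in the theory of Weyl semimetals.
The density of states of $\D$ is a multiple of $E^2$, and perturbation theory
indicates that it still vanishes at $E=0$ under weak disorder \cite{Fr}.
Nandkishore, Huse and Sondhi \cite{NHS} predicted that rare zero modes make it
positive, though smaller than any power of the coupling. Buchhold, Diehl and
Altland \cite{BDA} argued that it remains zero. The numerical evidence is
reviewed in \cite{PW}, and magnetic disorder is studied in \cite{SDB}.

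For a random electric potential, Ziegler and Sinner \cite{ZS} argued for
positivity by adapting Wegner's lower bound \cite{We}; see \cite{HM} for that
bound in the Anderson model. The method needs eigenvalues which are monotone in
the random variables, and this fails for magnetic fields. For the same reason
upper bounds for random magnetic Schr\"odinger operators are delicate
\cite{HK,EH}, and those in \cite{EH} are not proportional to the volume. We
know of no earlier proof of positivity in the magnetic case, nor of an
exponentially small upper bound for either kind of disorder.

We answer both questions for potentials
\[
\vec A(x)=\sum_{j\in\Z^3}\vec\omega_j\,u(x-j)
\]
with bounded independent coefficients; the assumptions are listed in \S2.
Theorems~\ref{main1} and \ref{main2} give constants $c,C>0$ such that
\begin{itemize}
\item on a torus of side $N$, the least $t>0$ for which $\mathbb{P}_{tA}$ has a
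zero mode lies between $c(\log N)^{-1/3}$ and $C(\log N)^{-1/3}$, with
probability tending to one as $N\to\infty$;
\item in $\R^3$, for $0<t\le c$, the density of states $\rho_t$ of $\D_{tA}$
satisfies
\[
\exp(-Ct^{-3})\le\rho_t(E)\le\exp(-ct^{-3})
\quad\text{for almost all } |E|\le\exp(-ct^{-3});
\]
\item for $\exp(-ct^{-3})\le E\le ct$, the number of states per unit volume in
$[-E,E]$ lies between $cE^3$ and $CE^3$.
\end{itemize}
Electric disorder is covered by the same proofs. For bounded disorder this
confirms the picture of \cite{NHS} and determines the order of the exponent.
The number $t^{-3}$ is the volume which a potential of size $t$ must fill in
order to imitate a dilate of \eqref{LY}.

In \S3 we show that, up to exponentially large scales, the random operator is
a small perturbation of $\D$ after a change of frame. Correctors, and their
control by sensitivity estimates and concentration, are ideas from
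homogenization theory \cite{AL,GO}. Here there is no coercivity, and we
replace it by a continuity argument in the coupling. In \S4 we prove a Wegner
estimate which is proportional to the volume and needs no monotonicity. As in
\cite{EH}, it is the current that moves the eigenvalues; the additional
ingredient is a bound on the number of times they cross a given level. In \S5
we insert a Loss--Yau potential into a typical field, following the
rare-region idea of \cite{NHS}, and detect it by a Birman--Schwinger operator.

\section{Preliminaries}

Let $\sigma_0=\I$ be the $2\times2$ identity matrix. Let $\mathcal J$ be one of
the sets $\{1,2,3\}$, $\{0\}$, $\{0,1,2,3\}$, and define
\begin{equation}
V(x)=\sum_{j\in\Z^3}\sum_{a\in\mathcal J}\omega_{j,a}\,u(x-j)\,\sigma_a,
\qquad H=\D+tV .
\end{equation}
When $\mathcal J=\{1,2,3\}$ we have $H=\D_{tA}$ and $H^2=\mathbb{P}_{tA}$.
The following conditions are in force for the rest of the paper.
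\begin{enumerate}
\item[(A1)] $u\in C_0^\infty(\R^3)$ is even and non-negative, and
$\sum_ju(x-j)=1$.
\item[(A2)] The $\omega_{j,a}$ are independent, with a common even density $p$
which is positive on $(-1,1)$ and zero elsewhere. Moreover
$\sqrt p\in H^1(\R)$, and the law of $\omega_{j,a}$ is the image of the
standard Gaussian law under a Lipschitz map.
\end{enumerate}
An example is $p(s)=\cos^2(\pi s/2)$ on $(-1,1)$. The letters $c,C$ denote
positive constants which depend only on $u$ and $p$.

We need two consequences of (A2). First, $p'/p$ has mean zero and finite
variance with respect to $p$. Second, Gaussian concentration \cite{Le} gives,
for any finite number of the variables and the Euclidean distance,
\begin{equation}\label{conc}
\Prob\{\mathrm{dist}(\omega,\mathcal S)>r\}\le Ce^{-cr^2}
\qquad\text{whenever }\Prob(\mathcal S)\ge\tfrac14 .
\end{equation}

On the torus $\T_R=\R^3/R\Z^3$, with $R$ an integer, we define $V$ using
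independent variables indexed by $\Z^3/R\Z^3$. For $N$ a power of $2$, let
$H_N$ be $\D+tV$ on $\T_N$ with antiperiodic boundary conditions. This choice
makes the free operator invertible. The density of states measures are
\[
\nu_N(I)=N^{-3}\,\EE\tr 1_I(H_N),\qquad
\nu(I)=\EE\tr\bigl(1_{[0,1]^3}\,1_I(H)\,1_{[0,1]^3}\bigr).
\]
It is standard, and follows from finite speed of propagation, that
$\nu_N\to\nu$ vaguely.

The spectral flow through $E$ of a path of operators $\D+U$ on $\T_N$ is the
net number of eigenvalues which pass from $(-\infty,E)$ to $[E,\infty)$. The
Hermitian potentials $U$ form a vector space, so the flow depends only on the
endpoints of the path.

Finally, write $\langle\varphi\rangle$ for the mean of a periodic function on
$\T_R$. If $\langle\varphi\rangle=0$, the Poincar\'e, Calder\'on--Zygmund and
Gagliardo--Nirenberg inequalities give
\begin{gather}
R^{-1}\|\varphi\|_q+\|\nabla\varphi\|_q\le C\|\D\varphi\|_q\qquad(q=2,6),
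\label{CZ}\\
\|\varphi\|_6\le C\|\nabla\varphi\|_2,\qquad
\|\varphi\|_\infty\le C\|\nabla\varphi\|_2^{1/2}\|\nabla\varphi\|_6^{1/2}.
\label{GN}
\end{gather}
By scaling, the constants do not depend on $R$.

\section{A corrector}

All functions in this section are periodic. Let $U$ be a smooth Hermitian
matrix potential on $\T_R$. A \emph{corrector} for $U$ consists of a
$2\times2$ matrix function $\Phi$ and a constant matrix $\Lambda$ with
\[
(\D+U)\Phi=\Lambda,\qquad\langle\Phi\rangle=\I .
\]
Its \emph{size} is $\|\Phi-\I\|_\infty+R|\Lambda|$. The matrix
$\Lambda=\langle\Phi^*(\D+U)\Phi\rangle$ is Hermitian. For any spinor
$\varphi$,
\begin{equation}\label{key}
(\D+U)\Phi\varphi=\D\varphi+\Lambda\varphi
-i\sum_{a=1}^3\sigma_a(\Phi-\I)\partial_a\varphi .
\end{equation}

\begin{lemma}\label{green}
There is $\delta_0>0$ with the following property. Suppose that $U$ has a
corrector of size $\delta\le\delta_0$. Then for each $f\in L^2$ there is
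exactly one $v=\G f\in H^1$ such that $\langle v\rangle=0$ and $(\D+U)v-f$ is
constant. The constant is $-\langle\Phi^*f\rangle$, the operator $\G$ is
self-adjoint, and
\begin{gather}
\|\G f\|_6\le C\|f\|_2,\qquad \|(\G-\G_0)f\|_6\le C\delta\|f\|_2,\label{G6}\\
\|\G f\|_\infty\le C\|f\|_2^{2/3}\|f\|_\infty^{1/3},\label{Ginf}
\end{gather}
where $\G_0$ is the corresponding operator for $U=0$.
\end{lemma}

\begin{proof}
Let $\Pi f=f-\langle f\rangle$, and suppose that $v$ is a solution. Write
$v=\Phi(\varphi+e)$, where $\langle\varphi\rangle=0$ and $e$ is constant.
Since $\langle v\rangle=0$, we have $e=-\langle(\Phi-\I)\varphi\rangle$.
Applying $\Pi$ to \eqref{key}, we get
\[
\D(\varphi-\G_0f)=-\Lambda\varphi+i\,\Pi\sum_a\sigma_a(\Phi-\I)\partial_a\varphi .
\]
By \eqref{CZ},
$\|\nabla(\varphi-\G_0f)\|_q\le C\delta\|\nabla\varphi\|_q$ for $q=2,6$, if
$f\in L^q$. For small $\delta_0$ this yields
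$\|\nabla\varphi\|_q\le C\|f\|_q$.

In particular $\Pi(\D+U)\Pi$ is injective on functions of mean zero. It is
self-adjoint with compact resolvent, hence invertible, and $\G$ is its inverse
composed with $\Pi$. The estimates follow from \eqref{GN} and
$\|f\|_6\le\|f\|_2^{1/3}\|f\|_\infty^{2/3}$. The constant is found from
$\langle\Phi^*(\D+U)v\rangle=\Lambda\langle v\rangle=0$.
\end{proof}

\begin{lemma}\label{stab}
Let $U$ be as in Lemma~\ref{green}. Let $W$ be a smooth Hermitian potential,
and put $\kappa=\|W\|_2^{2/3}\|W\|_\infty^{1/3}$. If $\kappa\le c$, then $U+W$
has exactly one corrector $(\Phi',\Lambda')$, and
\[
\|\Phi'-\Phi\|_\infty\le C\kappa,\qquad
R|\Lambda'-\Lambda|\le CR^{-1/2}\|W\|_2 .
\]
\end{lemma}

\begin{proof}
The corrector equation for $U+W$ is equivalent to
$\Phi'=\Phi-\G(W\Phi')$. By \eqref{Ginf}, $\G W$ has norm at most $C\kappa$ on
$L^\infty$. This gives existence, uniqueness and the first bound. Since
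$\langle\Phi^*(\D+U+W)\Phi'\rangle=\Lambda'$ and
$\langle\Phi^*(\D+U)\Phi'\rangle=\Lambda$, we have
$\Lambda'-\Lambda=\langle\Phi^*W\Phi'\rangle$. The second bound follows by
Cauchy--Schwarz.
\end{proof}

\begin{theorem}\label{corr}
For every $\delta>0$ there is $c_\delta>0$ such that the following holds when
$0<t\le c_\delta$ and $t^{-1}\le R\le\exp(c_\delta t^{-3})$. With probability
at least $1-R^{-3}$, each of the potentials $sV$, $0\le s\le t$, has a
corrector of size at most $\delta$ on $\T_R$.
\end{theorem}

\begin{proof}
We may assume that $\delta\le\delta_0$. Fix $s\in[0,t]$, and let $\mathcal S$
be the event that $sV$ has a corrector of size at most $\delta_0$. We first
prove, for a suitable $b=b(\delta)>0$ and small $t$, that
\begin{equation}\label{boot}
\Prob(\mathcal S)\ge\tfrac12\quad\Longrightarrow\quad
\Prob\{\text{no corrector of size}\le\delta/2\}\le CR^3e^{-bt^{-3}} .
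\end{equation}

Let $F$ be the real or imaginary part of an entry of $R\Lambda$, or of
$\Phi(j)$ for a lattice point $j$. There are at most $CR^3$ such functions.
Let $m_F$ be a median of $F$ conditional on $\mathcal S$. The event
$\mathcal S$ is invariant under lattice translations, so we can take the
medians of $\Phi(j)$ to form a matrix $\Phi_0$ independent of $j$. The map
$\omega_{j,a}\mapsto-\omega_{-j,a}$ preserves the probability and replaces
$V(x)$ by $-V(-x)$. It therefore replaces $(\Phi(x),\Lambda)$ by
$(\Phi(-x),-\Lambda)$, and we can take the medians of $R\Lambda$ to be zero.

Each of the sets $\mathcal S\cap\{F\le m_F\}$ and $\mathcal S\cap\{F\ge m_F\}$
has probability at least $1/4$. Let $0<\varrho<1$. By \eqref{conc}, outside an
event of probability $CR^3\exp(-c\varrho^2t^{-3})$, the point $\omega$ is
within distance $\varrho t^{-3/2}$ of all these sets. Two configurations at
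such a distance give potentials $sV$ whose difference $W$ satisfies
\[
\|W\|_\infty\le Ct,\qquad \|W\|_2\le C\varrho t^{-1/2}.
\]
Thus $\kappa\le C\varrho^{2/3}$, and $R^{-1/2}\|W\|_2\le C\varrho$ since
$R\ge t^{-1}$. If $\varrho$ is small, Lemma~\ref{stab} shows that $sV$ has a
unique corrector at $\omega$, that $\|\Phi\|_\infty\le C$, and that
\[
R|\Lambda|+\max_j|\Phi(j)-\Phi_0|\le C\varrho^{2/3}.
\]
Now $\Lambda=\langle sV\Phi\rangle$, so $|\D\Phi|\le Ct$. The interior elliptic
estimate on balls of radius $1/t$ gives
$|\Phi(x)-\Phi(y)|\le C(t|x-y|)^{1/2}$. Hence
$\|\Phi-\Phi_0\|_\infty\le C(\varrho^{2/3}+t^{1/2})$. Taking the mean, we
obtain the same bound for $|\I-\Phi_0|$. The size of the corrector is therefore
at most $C(\varrho^{2/3}+t^{1/2})$, and a suitable choice of $\varrho$ proves
\eqref{boot}.

Next divide $[0,t]$ by points $0=s_0<s_1<\dots$ into at most $C_\delta R$
intervals of length at most $(C_\delta R)^{-1}$. If $C_\delta$ is large enough,
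Lemma~\ref{stab} shows that a corrector of size at most $\delta/2$ for $s_kV$
gives one of size at most $\delta$ for every $sV$ with $s_k\le s\le s_{k+1}$.
Choose $c_\delta\le b/8$ so small that the bound in \eqref{boot} is at most
$C_\delta^{-1}R^{-4}$ throughout the stated range. The hypothesis of
\eqref{boot} holds at $s_0=0$, and its conclusion at $s_k$ implies its
hypothesis at $s_{k+1}$. So the conclusion holds at every $s_k$. It remains to
add the exceptional probabilities.
\end{proof}

\section{A Wegner estimate}

We use a small number $\delta\le\delta_0/2$ and a large power $M$ of $2$. They
will be fixed in the proof of Theorem~\ref{wegner}; until then the constants do
not depend on them. From now on $t$ is sufficiently small. Call a power $\ell$
of $2$ \emph{admissible} if
\[
t^{-1}\le\ell\le\tfrac15\exp(c_\delta t^{-3}).
\]

Let $N\ge8\ell$. By a cube we mean one which is made of unit cubes centred at
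lattice points. Divide $\T_N$ into cubes $K$ of side $\ell$, called
\emph{blocks}, and let $nK$ be the concentric dilate of $K$ by the factor $n$.
The variables in $5K$ define a potential $tV$ on $\T_{5\ell}$ which agrees with
the original one on $3K$. The block is \emph{good} if this potential has a
corrector $(\Phi,\Lambda)$ of size at most $2\delta$, and \emph{bad} otherwise.

For $j\in K$, let $\mathcal B_j$ be the event that $K$ is bad for some values
of the variables $\omega_{j,a}$ at the site $j$. This event depends only on the
other variables. By Lemma~\ref{stab}, a change at one site alters the size of a
small corrector by at most $Ct\le\delta$. Theorem~\ref{corr} therefore gives
\begin{equation}\label{bad}
\Prob\{K\text{ is bad}\}\le\Prob(\mathcal B_j)\le\ell^{-3}.
\end{equation}

\begin{lemma}\label{cacc}
For every block $K$ and every $\psi\in H^1(3K)$,
\[
\|\nabla\psi\|_{L^2(2K)}\le C\|H_N\psi\|_{L^2(3K)}+Ct\|\psi\|_{L^2(3K)} .
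\]
If $K$ is good, then also
\[
\|\nabla(\Phi^{-1}\psi)\|_{L^2(2K)}\le
C\|H_N\psi\|_{L^2(3K)}+C\ell^{-1}\|\psi\|_{L^2(3K)} .
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_0^\infty(3K)$ with $\chi=1$ on $2K$ and
$|\nabla\chi|\le C/\ell$. Compactly supported spinors satisfy
$\|\nabla\varphi\|_2=\|\D\varphi\|_2$. Apply this to $\varphi=\chi\psi$ for the
first bound. For the second, apply it to $\varphi=\chi\Phi^{-1}\psi$ and use
\eqref{key}, whose last term can be absorbed.
\end{proof}

We shall need a weight. Let $0<w\le1$ be a non-random function on $\T_N$ with
$|\nabla\log w|\le1/\ell$. For real $E$, consider the eigenvalue problem
\begin{equation}\label{pencil}
(H_N-E)\psi_k=\mu_k\,w\,\psi_k .
\end{equation}
We choose the $\psi_k$ measurably in $\omega$ and orthonormal in $L^2(w\,dx)$.
For a cube $Q$, set
\[
u_Q=\sum_{j\in Q}u(\cdot-j),\qquad m_Q(\psi)=\int u_Q|\psi|^2 .
\]
We say that $\psi$ is \emph{flat on $Q$} if $m_Q(\psi)>0$ and
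$m_Q(\psi-e)\le10^{-4}m_Q(\psi)$ for some constant spinor $e$.

\begin{lemma}\label{cross}
Let $Q$ be a cube of side $r\le\ell$, and let $\mathcal B$ be an event which
depends only on the variables outside $Q$. For any interval $I$,
\[
\EE\Bigl[1_{\mathcal B}\sum_{\substack{\mu_k\in I\\ \psi_k\text{ flat on }Q}}
m_Q(\psi_k)\Bigr]\le Ct^{-1}r^{3/2}\,|I|\,\Prob(\mathcal B).
\]
\end{lemma}

\begin{proof}
Put $b_a(\psi,\psi')=\int u_Q\,\psi^*\sigma_a\psi'$. A constant spinor $e$
satisfies $|e^*\sigma_0e|=|e^*\bs e|=|e|^2$, so that
$|e^*\sigma_ae|\ge|e|^2/\sqrt3$ for some $a\in\mathcal J$. If $\psi$ is flat,
it follows that for some $a\in\mathcal J$
\begin{equation}\label{active}
|b_a(\psi,\psi)|\ge\tfrac12m_Q(\psi).
\end{equation}
Fix $a$, and call a flat spinor \emph{active} if \eqref{active} holds. It
suffices to estimate the expectation of $1_{\mathcal B}X$, where $X$ is the sum
of $|b_a(\psi_k,\psi_k)|$ over the active $\psi_k$ with $\mu_k\in I$.

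We first observe that a family of active spinors which are pairwise orthogonal
for $b_a$ has at most $C$ members. Normalize them in the seminorm $m_Q^{1/2}$.
Each is then within $0.01$ of a constant spinor, and these constants lie in a
ball of radius $1.01$ in a space of complex dimension two. If two of the
constants were within $0.01$ of each other, the corresponding spinors would
satisfy $|b_a(\psi,\psi')|\ge\frac12-0.03$. This proves the observation.

Let $\mathbf e$ be the vector with entries $1$ at the indices $(j,a)$,
$j\in Q$, and $0$ elsewhere. Along a line $\omega+s\mathbf e$, the operator
changes by $st\,u_Q\sigma_a$. The eigenvalues of \eqref{pencil} lie on analytic
branches $\mu(s)$ \cite{Ka}, and distinct branches meet at only countably many
values of $s$. We discard these values. At every other $s$,
\[
t\,b_a(\psi,\psi')=\mu'(s)\int w\,\psi^*\psi'
\]
on the eigenspace of $\mu(s)$.

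Fix a level $\mu$, and collect all the $\psi_k$ along the line whose eigenvalue
is $\mu$. They are pairwise orthogonal for $b_a$. For equal values of $s$ this
follows from the last formula. For $s\neq s'$, subtracting the two eigenvalue
equations gives $(s-s')t\,b_a(\psi,\psi')=0$. Hence at most $C$ of them are
active. Changing variables from $s$ to $\mu$ on each branch, we obtain
\[
t\int X(\omega+s\mathbf e)\,ds\le C|I| .
\]

Let $\mathbf p$ be the joint density of the variables $\omega_{j,a}$, $j\in Q$.
On each line, $\sup_s\mathbf p\le\int|\partial_s\mathbf p|\,ds$. By Fubini's
theorem, the expectation of $X$ over these variables is at most
\[
Ct^{-1}|I|\;\EE\Bigl|\sum_{j\in Q}\frac{p'}{p}(\omega_{j,a})\Bigr|
\le Ct^{-1}r^{3/2}|I| .
\]
Now integrate over the remaining variables.
\end{proof}

\begin{theorem}\label{wegner}
The numbers $\delta$ and $M$ can be fixed so that the following holds for all
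small $t$. If $\ell$ is admissible, $|E|\le1/(2\ell)$ and
$I\subset[-1/(2\ell),1/(2\ell)]$ is an interval, then
\[
\EE\,\#\{k:\mu_k\in I\}\le Ct^{-1}\ell^{-3/2}\,|I|\int_{\T_N}w .
\]
\end{theorem}

\begin{proof}
Let $\psi=\psi_k$ with $\mu_k\in I$. Then $|H_N\psi|\le\ell^{-1}|\psi|$
pointwise. With $w_K=\max_{3K}w$, we have
\[
\sum_Kw_K\,m_K(\psi)\ge1,\qquad \sum_Kw_K\|\psi\|_{L^2(3K)}^2\le C .
\]
Divide each good block into $M^3$ equal cubes, and each bad block into unit
cubes. In a bad block apply the Poincar\'e inequality to $\psi$ on a
neighbourhood of each small cube. In a good block apply it to $\Phi^{-1}\psi$,
and use $|\psi-\Phi^{-1}\psi|\le C\delta|\psi|$. In both cases
Lemma~\ref{cacc} gives
\[
\sum_{Q\subset K}\min_e m_Q(\psi-e)\le
C(\delta^2+M^{-2}+t^2)\,\|\psi\|_{L^2(3K)}^2 .
\]
If $\psi$ is not flat on $Q$, then $m_Q(\psi)\le10^4\min_em_Q(\psi-e)$. We can
therefore fix $\delta$ and $M$ so that, for small $t$, such cubes contribute at
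most $1/2$ to $\sum_Kw_Km_K(\psi)$. Thus
\[
1\le2\sum_Kw_K\sum_{\substack{Q\subset K\\ \psi\text{ flat on }Q}}m_Q(\psi).
\]

Sum this over the eigenvalues in $I$ and take expectations. For the cubes of
side $\ell/M$, drop the condition that $K$ be good and use Lemma~\ref{cross}
with $\mathcal B$ the whole space. For the unit cube centred at $j$, use it
with $\mathcal B=\mathcal B_j$, together with \eqref{bad}. The result is at
most
\[
Ct^{-1}|I|\sum_Kw_K\bigl(M^{3/2}\ell^{3/2}+1\bigr).
\]
Since $\sum_Kw_K\le C\ell^{-3}\int w$, the theorem follows.
\end{proof}

\section{A Birman--Schwinger operator}

Let $\Omega$ be the unit ball in $\R^3$, and let
$G=1_\Omega\D^{-1}1_\Omega$. This is a compact self-adjoint operator on
$[L^2(\Omega)]^2$.

\begin{lemma}\label{model}
There is a potential $W_0=\sum_{a\in\mathcal J}\xi_a\sigma_a$, with real
$\xi_a\in C_0^\infty(\frac12\Omega)$, such that $-1$ is an eigenvalue of $GW_0$
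and one of the following holds:
\begin{enumerate}
\item[(i)] $W_0$ is scalar and does not change sign;
\item[(ii)] the eigenvalue $-1$ is algebraically simple, and its eigenvector
satisfies $(W_0\psi,\psi)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $0\in\mathcal J$, take a non-zero $\xi\ge0$. The self-adjoint compact
operator $\xi^{1/2}G\xi^{1/2}$ is not zero, so a real multiple of $\xi$
satisfies (i).

Otherwise we start from \eqref{LY}. For $|\vec A|\in L^3$, the operator
\[
T_A=\mathrm{sgn}(\D)\,|\D|^{-1/2}(\bs\cdot\vec A)\,|\D|^{-1/2}
\]
is compact on $[L^2(\R^3)]^2$ and depends continuously on $\vec A$. Its
eigenvectors for $-1$ correspond to the solutions of $\D_A\psi=0$ in
$\dot H^{1/2}$.

For the potential \eqref{LY} these solutions form a one-dimensional space
\cite{ES}; we recall why. Stereographic projection turns the equation into
$Dv=\frac32(2\psi\psi^*-\I)v$ on $\mathbb S^3$, where $D$ is the Dirac
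operator, $|\psi|=1$ and $D\psi=\frac32\psi$. Since $D$ has no spectrum in
$(-\frac32,\frac32)$, we must have $v=v_++v_-$ with
$Dv_\pm=\pm\frac32v_\pm$. The equation then says that $v_+$ is pointwise
parallel to $\psi$ and $v_-$ is pointwise orthogonal to it. In a suitable
trivialization over $\mathbb S^3=SU(2)$, both $\psi$ and $v_+$ are constant,
while $v_-(q)=q^{-1}e$ with $e$ constant. So $v_-=0$ and
$v\in\mathbb C\psi$.

Since $(\bs\cdot\vec A\,\psi,\psi)<0$, the equation
$\D_A\psi_1=\bs\cdot\vec A\,\psi$ has no solution. Hence $-1$ is an
algebraically simple eigenvalue of $T_A$. The operator $T_A$ is similar to its
adjoint, so its spectrum is symmetric about the real axis. A sufficiently close
approximation of $\vec A$ in $C_0^\infty$ therefore has a simple real
eigenvalue near $-1$, and $(\bs\cdot\vec A\,\psi,\psi)$ remains non-zero.
Multiply this potential by a constant to move the eigenvalue to $-1$, and
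dilate it so that its support lies in $\frac12\Omega$. The non-zero
eigenvalues of $T_A$ and $G\,\bs\cdot\vec A$ then agree, with their algebraic
multiplicities, because $XY$ and $YX$ always have this property.
\end{proof}

We now insert a dilate of $W_0$ into the random potential. Choose
$\theta\in C_0^\infty(-1,1)$ with $\theta\ge0$ and $\int\theta p=1$. Let
$L=L_0/t$, where $L_0$ is a large constant. For $0\le s\le2$, define
\[
(\Theta_s\omega)_{j,a}=\omega_{j,a}+sL_0^{-1}\xi_a(j/L)\,\theta(\omega_{j,a}).
\]
Then $H_N(\Theta_s\omega)=H_N(\omega)+sW$, where
\begin{equation}\label{W}
W(x)=L^{-1}\sum_{j,a}\xi_a(j/L)\,\theta(\omega_{j,a})\,u(x-j)\,\sigma_a .
\end{equation}
This potential is supported in $L\Omega$, and $|W|\le C/L$. Fix $L_0$ so large
that $\Theta_s$ acts on each variable as a diffeomorphism of $(-1,1)$ which
takes $p$ to a density at most $2p$. Only $Ct^{-3}$ variables are moved. The
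law of $\Theta_s\omega$ thus has a density $Z_s$ with respect to that of
$\omega$, which depends only on the variables in $\frac12L\Omega$, and
\begin{equation}\label{cost}
Z_s\le\exp(C_1t^{-3}).
\end{equation}

For the rest of this section, $\ell$ is the power of $2$ in
$[t^{-8},2t^{-8})$, which is admissible for small $t$. We assume that
$N\ge8\ell$ and $|E|\le1/(2\ell)$. When $\mathcal R=(H_N-E)^{-1}$ exists, let
$g$ be the operator $L^{-1}1_{L\Omega}\mathcal R1_{L\Omega}$, transferred to
$[L^2(\Omega)]^2$ by the unitary dilation.

\begin{lemma}\label{env}
As $t\to0$, the operator $g$ exists with probability tending to one, and
$\|g-G\|\to0$ in probability. Both statements are uniform in $N$ and $E$.
\end{lemma}

\begin{proof}
Place the blocks so that one of them, $K$, contains $L\Omega$. Apply
Theorem~\ref{wegner} with $w(x)=\exp(-\mathrm{dist}(x,0)/\ell)$ and
$I=[-t^2\ell^{-3/2},t^2\ell^{-3/2}]$. With probability at least $1-Ct$, no
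$\mu_k$ lies in $I$. In that case $\mathcal R$ exists. The eigenvalues of
$w^{1/2}\mathcal Rw^{1/2}$ are the numbers $1/\mu_k$, and $w\ge c$ on $3K$, so
\begin{equation}\label{apriori}
\|1_{3K}\mathcal R1_{3K}\|\le Ct^{-2}\ell^{3/2}.
\end{equation}
Let $\eta\in(0,\delta_0]$. By Theorem~\ref{corr}, with probability tending to
one the periodic potential associated with $K$ has a corrector of size at most
$\eta$. Suppose that both events occur, and let $\G$ be the operator of
Lemma~\ref{green} on $\T_{5\ell}$.

Let $f$ be supported in $L\Omega$ with $\|f\|_2=1$, and put $v=\G f$. By
\eqref{G6} and duality, $\|v\|_2\le C\|f\|_{6/5}\le CL$. With the cut-off
function $\chi$ from Lemma~\ref{cacc},
\[
(H_N-E)\chi v=f+h,\qquad
h=-\chi\langle\Phi^*f\rangle+[\D,\chi]v-E\chi v .
\]
Here $h$ is supported in $3K$, and $\|h\|_2\le CL/\ell$. Let $f'$ be a second
such function, with corresponding $v'$ and $h'$. Using
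$\mathcal Rf=\chi v-\mathcal Rh$ and the same identity for $f'$, we find
\[
(\mathcal Rf,f')=(\G f,f')-(h,\chi v')+(h,\mathcal Rh').
\]
By \eqref{apriori}, the last two terms are bounded by
$CL^2(\ell^{-1}+t^{-2}\ell^{-1/2})\le CtL$. By \eqref{G6}, the first differs
from $(\G_0f,f')$ by at most $C\eta L$. Finally, the kernels of $\G_0$ and
$\D^{-1}$ differ by $O(\ell^{-2})$ on $L\Omega\times L\Omega$. Altogether
$\|g-G\|\le C(t+\eta)$, and $\eta$ was arbitrary.
\end{proof}

\begin{theorem}\label{plant}
There are $\varepsilon\in(0,1)$ and a fixed sign with the following property.
With probability tending to one as $t\to0$, uniformly in $N$ and $E$, the
spectral flow through $E$ of the path
\[
H_N+sW,\qquad 1-\varepsilon\le s\le1+\varepsilon,
\]
is non-zero and has this sign.
\end{theorem}

\begin{proof}
Put $\widetilde W(y)=LW(Ly)$. These potentials are uniformly bounded, and
$\EE\widetilde W\to W_0$ uniformly. The integral of $\widetilde W$ against a
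bounded function has variance $O(L^{-3})$. Hence $\widetilde W\to W_0$ in
probability, for the weak-$*$ topology of $L^\infty(\Omega)$, which is
metrizable on bounded sets. In view of Lemma~\ref{env}, it suffices to prove
the conclusion eventually along any sequence of configurations for which
$g\to G$ in norm and $\widetilde W\to W_0$ weak-$*$.

Restriction to $L\Omega$, followed by dilation, identifies $\ker(H_N+sW-E)$
with $\ker(1+sg\widetilde W)$. Let $\Gamma$ be the circle whose diameter joins
$-(1-\varepsilon)^{-1}$ and $-(1+\varepsilon)^{-1}$. Choose $\varepsilon$ so
that $-1$ is the only point of the spectrum of $GW_0$ on or inside $\Gamma$.

Write $G=XY$ with $X$ and $Y$ compact. Then $Y\widetilde WX\to YW_0X$ in norm.
So $G\widetilde W$ eventually has the same total algebraic multiplicity inside
$\Gamma$ as $GW_0$. Its resolvent
\[
(z-G\widetilde W)^{-1}=z^{-1}\bigl(1+X(z-Y\widetilde WX)^{-1}Y\widetilde W\bigr)
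\]
is uniformly bounded on $\Gamma$. It follows that $g\widetilde W$ has this
multiplicity too, and has no spectrum on $\Gamma$.

In case (i) of Lemma~\ref{model}, $\widetilde W$ has the sign of $W_0$. The
eigenvalues of $g\widetilde W$ are then real, and the form
$(\widetilde Wv,v)$ is definite, with that sign, on each eigenspace of a
non-zero eigenvalue.

In case (ii) there is exactly one eigenvalue inside $\Gamma$. It is real,
because $g\widetilde W$ and its adjoint $\widetilde Wg$ have the same non-zero
spectrum. The normalized eigenvectors $v=-sg\widetilde Wv$ form a relatively
compact set, and each limit is an eigenvector of $GW_0$ for $-1$. Thus
$(\widetilde Wv,v)$ eventually has the sign of $(W_0\psi,\psi)$.

In both cases $E$ is an eigenvalue of $H_N+sW$ for some $s$ in the open
interval, and for neither endpoint. By first order perturbation theory, every
crossing is transversal and has the stated sign.
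\end{proof}

\section{The main results}

Let $\tau_N$ be the least $t>0$ for which $\D+tV$ has a zero mode on $\T_N$,
with $\tau_N=\infty$ if there is none.

\begin{theorem}\label{main1}
Assume {\rm(A1)} and {\rm(A2)}. There are $c,C>0$ such that, as $N\to\infty$
through the powers of $2$,
\[
\Prob\bigl\{\,c(\log N)^{-1/3}\le\tau_N\le C(\log N)^{-1/3}\,\bigr\}
\longrightarrow1 .
\]
\end{theorem}

\begin{proof}
For the lower bound, fix a small $\eta>0$ and take $t^3=c_\eta/\log N$. By
Theorem~\ref{corr} with $R=N$, outside an event of probability $N^{-3}$, every
$sV$ with $s\le t$ has a corrector of size at most $\eta$. Suppose that
$(\D+sV)\psi=0$. The spinor $\varphi=\Phi^{-1}\psi$ is antiperiodic, so
$\|\D\varphi\|_2=\|\nabla\varphi\|_2\ge\pi N^{-1}\|\varphi\|_2$. Then
\eqref{key} gives $\|\nabla\varphi\|_2\le C\eta\|\nabla\varphi\|_2$, and hence
$\psi=0$.

For the upper bound take $t^3=C_1/\log N$, with $C_1$ from \eqref{cost}. Let
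$F(\omega)$ be the spectral flow through $0$ of $\D+sV$, $0\le s\le t$. If
$\tau_N>t$ then $F=0$, so it is enough to prove that $\Prob\{F=0\}\to0$.

Choose $n\ge c(N/L)^3$ lattice points at mutual distances at least $2L$. Let
$z$ be uniformly distributed among them, independently of $\omega$. Let
$\omega^\pm$ be obtained from $\omega$ by the map $\Theta_{1\pm\varepsilon}$,
centred at $z$. The density of the law of $\omega^\pm$ with respect to that of
$\omega$ is an average of $n$ independent variables of mean one. By
\eqref{cost} each is bounded by $N$, so the density has variance at most
$N/n$, which tends to zero. The total variation distances from the laws of
$\omega^\pm$ to that of $\omega$ therefore tend to zero.

Replacing $F$ by $-F$ if necessary, we see from Theorem~\ref{plant} that
$F(\omega^+)\ge F(\omega^-)+1$ with probability tending to one. Consequently
\[
\Prob\{F\le0\}\le\Prob\{F\le-1\}+o(1),
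\]
as required.
\end{proof}

\begin{theorem}\label{main2}
Assume {\rm(A1)} and {\rm(A2)}. There are $c,C>0$ such that the following hold
for $0<t\le c$, with $E_t=\exp(-ct^{-3})$.
\begin{enumerate}
\item[(i)] On $[-E_t,E_t]$ the measure $\nu$ has a density $\rho_t$, and almost
everywhere
\[
\exp(-Ct^{-3})\le\rho_t(E)\le\exp(-ct^{-3}).
\]
\item[(ii)] For $E_t\le E\le ct$,
\[
cE^3\le\nu([-E,E])\le CE^3 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the estimates for $\nu_N$, uniformly in large $N$, and then pass to
the limit.

(i) If $c$ is small, there is an admissible $\ell$ with
$1/(8E_t)\le\ell\le1/(4E_t)$. Theorem~\ref{wegner}, with $w=1$ and $E=0$, gives
\[
\nu_N(I)\le Ct^{-1}E_t^{3/2}|I|\le E_t|I|
\]
for intervals $I\subset[-2E_t,2E_t]$. This proves absolute continuity and the
upper bound.

For the lower bound let $I\subset[-E_t,E_t]$ be an interval. For small $t$,
Theorem~\ref{plant} applies to each $E\in I$. With probability at least $1/2$,
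some analytic eigenvalue branch $\lambda_k(s)$ of $H_N+sW$ takes the value $E$
at a point of $[0,2]$. Integration over $E$ gives
\[
\tfrac12|I|\le\EE\int_0^2\sum_k1_I(\lambda_k(s))\,|\lambda_k'(s)|\,ds .
\]
If $\psi_k$ is the normalized eigenfunction, then
$|\lambda_k'|=|(W\psi_k,\psi_k)|\le CL^{-1}\int_{L\Omega}|\psi_k|^2$. Recall
that $H_N(\omega)+sW=H_N(\Theta_s\omega)$. By \eqref{cost} and translation
invariance,
\[
\tfrac12|I|\le CL^{-1}e^{C_1t^{-3}}\,
\EE\tr\bigl(1_{L\Omega}1_I(H_N)\bigr)\le CL^2e^{C_1t^{-3}}\nu_N(I).
\]
This is the lower bound.

(ii) Let $\ell$ be admissible. In each good block choose a non-zero
$\varphi\in H_0^1(K)$ with $\|\nabla\varphi\|_2\le C\ell^{-1}\|\varphi\|_2$. By
\eqref{key}, $\|H_N\Phi\varphi\|_2\le C\ell^{-1}\|\Phi\varphi\|_2$. The
supports of these functions do not overlap, so the min-max principle for
$H_N^2$ and \eqref{bad} give
\[
\nu_N([-C/\ell,C/\ell])\ge\tfrac12\ell^{-3}.
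\]

In the other direction, let $\psi$ lie in the spectral subspace of $H_N$ for
$[-1/\ell,1/\ell]$, so that $\|H_N\psi\|_2\le\ell^{-1}\|\psi\|_2$. Divide each
good block into $M_1^3$ equal cubes, and require $\Phi^{-1}\psi$ to have mean
zero on each of them. In each bad block, require $\psi$ to have mean zero on
every unit cube. The Poincar\'e inequality and Lemma~\ref{cacc} give
\[
\|\psi\|_2^2\le C(M_1^{-2}+t^2)\|\psi\|_2^2 .
\]
For a large constant $M_1$ and small $t$, this forces $\psi=0$. The dimension
of the subspace is thus at most the number of conditions imposed. By
\eqref{bad},
\[
\nu_N([-1/\ell,1/\ell])\le(2M_1^3+2)\,\ell^{-3}.
\]
In each of the two estimates choose $\ell$ comparable to $1/E$. It is
admissible when $E_t\le E\le ct$ and $c$ is small.
\end{proof}

\noindent{\sc Remarks}
\begin{enumerate}
\item Take $\mathcal J=\{1,2,3\}$ and $0<t\le c$. Since $\nu(\{0\})=0$, the
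operator $\mathbb{P}_{tA}$ almost surely has no zero modes in $\R^3$. Its
integrated density of states is
$\mathcal N(\lambda)=\nu([-\sqrt\lambda,\sqrt\lambda])$. This is of order
$\lambda^{3/2}$ for $E_t^2\le\lambda\le c^2t^2$, whereas
\[
2e^{-Ct^{-3}}\lambda^{1/2}\le\mathcal N(\lambda)\le2e^{-ct^{-3}}\lambda^{1/2}
\qquad(0<\lambda\le E_t^2).
\]
So the fields which have zero modes, although they are exceptional, change the
power law at the bottom of the spectrum, however weak the disorder.

\item The theorems determine the order of $\tau_N$ and of $\log\rho_t$. We have
not shown that $\tau_N^3\log N$ or $t^3\log\rho_t$ has a limit. The boundedness
of the variables is used throughout. For Gaussian variables, which are not
covered here, the exponent predicted in \cite{NHS} is $t^{-2}$.
\end{enumerate}

\end{document}
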